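\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Split}{{\tt Split}}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
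\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Example}[Proposition]{Example}
\newtheorem{Algorithm}[Proposition]{Algorithm}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[Mordell--Weil groups in polynomial time]{Higher descents and Mordell--Weil groups in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show, assuming the generalised Riemann hypothesis, that when $n$ is a power of $2$ an $n$-descent on an elliptic curve over a fixed number field can be carried out in time polynomial in $n$. We also prove height bounds on the resulting coverings that are uniform in $n$. Together these compute the Mordell--Weil group in time polynomial in the naive height of the curve, the regulator, and the order of the $2$-primary part of the Tate--Shafarevich group, whenever the last is finite. The exponent does not depend on the rank. Over $\Q$ the Birch and Swinnerton-Dyer conjecture then bounds the running time by a fixed power of the naive height.
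\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$. The elements of the Selmer group $\Sel_n(E/K)$ are the everywhere locally soluble $n$-coverings of $E$. Each point of $E(K)$ lifts to one of these curves, where its logarithmic height is smaller by a factor of about $2n$. Fisher and Sills \cite{FS} made this explicit for $n=2,3,4$, and used their bounds to find generators of large height.

For any fixed $n$ the search is still exponential. For example, finding a point of logarithmic height $T$ by $4$-descent over $\Q$ takes about $e^{T/12}$ steps, and $12$-descent \cite{F12} only improves the constant. To do better $n$ has to grow with $T$. The difficulty then moves to the descent, which in its usual form \cite{CFOSS} needs class groups and units of fields of degree about $n^2$, and the trivialisation of algebras of degree $n$. We show that for $n$ a power of $2$ both the descent and the search can be done in time polynomial in $n$.

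We fix $K$, and allow implied constants and exponents to depend on it. Let $E$ have equation
\[ y^2=x^3+a_4x+a_6, \qquad a_4,a_6\in\OO_K, \]
and discriminant $\Delta$. The \emph{naive height} $H$ is the largest of $2$, $|a_4|_v^3$ and $|a_6|_v^2$ as $v$ runs over the infinite places. We write $h(P)$ for the absolute logarithmic height of $x(P)$, and $\Reg$ for the regulator. If $E(K)[2]=0$ then $D$ is the absolute value of the discriminant of the field generated over $K$ by a point of order $2$. Otherwise $D=1$. In both cases $D\le H^{O(1)}$.

Our algorithms are randomised, and running times are expected running times. GRH means the Riemann hypothesis for all Hecke $L$-functions. It is used only to bound the running time: any answer returned is correct unconditionally.

\begin{Theorem}\label{thm:descent}
Assume GRH. Given $E$, the factorisation of $N_{K/\Q}(\Delta)$ and $n=2^k$, we can compute the order of $\Sel_n(E/K)$, and explicit cocycles generating it, in time polynomial in $n$, $\log H$ and $D$.
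\end{Theorem}

\begin{Theorem}\label{thm:points}
Assume GRH, and let $\nu=\dim\Sel_2(E/K)$. Given $E$, the factorisation of $N_{K/\Q}(\Delta)$ and $T\ge4$, we can list all $P\in E(K)$ with $h(P)\le T$ in time
\[ (T+\log H)^{\nu/2+O(1)}D^{O(1)}. \]
\end{Theorem}

So for curves with a rational point of order $2$ and bounded $2$-Selmer rank, a point can be found in time polynomial in the number of digits of the point and the curve, once the discriminant is factored. Our main theorem needs no hypothesis on the rank or the torsion.

\begin{Theorem}\label{thm:main}
Assume GRH. There is an algorithm which, given any $E/K$ with $\Sha(E/K)[2^\infty]$ finite, computes the rank and a set of generators of $E(K)$ in time polynomial in $H$, $\Reg$ and $\#\Sha(E/K)[2^\infty]$.
\end{Theorem}

\begin{Corollary}\label{cor:bsd}
Assume GRH and the full conjecture of Birch and Swinnerton-Dyer. Then for every elliptic curve $E/\Q$ generators of $E(\Q)$ can be computed in time $H^{O(1)}$, with an absolute exponent.
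\end{Corollary}

Manin's conditional algorithm \cite{Manin} bounds the heights of the generators and then searches, and the resulting time bound is exponential in a power of $H$. The Heegner point method \cite{ElkiesHeegner} avoids the search, but over $\Q$ it applies only in analytic rank $1$. Generators are expected often to have as many digits as a power of $H$ (see \cite{Hindry}). If so then Corollary~\ref{cor:bsd} is best possible apart from the exponent. We prove nothing about the finiteness of $\Sha$, and our exponents are too large for practical use.

In Sections~\ref{sec:primes} to~\ref{sec:mw} we
\begin{itemize}
\item solve conics over a tower of quadratic extensions, by reducing each conic to eight conics one step lower,
\item use these conics to pass from $\Sel_n$ to $\Sel_{2n}$,
\item find the points of height $O(n^2)$ above a given Selmer class by lattice reduction, and
\item show that the points found above random classes generate $E(K)$.
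\end{itemize}

Several of the ideas have earlier sources. Swinnerton-Dyer \cite{SD} gave a method for $2^k$-descent, and Fisher \cite{Fhigher} carried out the first few steps using only quadratic forms of ranks $3$ and $4$. Passing from a conic over a quadratic extension to quadratic forms over the base appears in \cite{Fhigher}, \cite{Kutas}, \cite{CKMZ}. Lemma~\ref{lem:reduce} is based on the method of Ivanyos, R\'onyai and Schicho \cite{IRS}, and Lemma~\ref{lem:sample} is a variant of the ideal sampling of de Boer, Pellet-Mary and Wesolowski \cite{BPW}. The search is a $p$-adic lattice method in the style of Coppersmith \cite{Copp}, Elkies \cite{Elkies} and Heath-Brown. Such a method was combined with $n$-descent, for the purpose of counting points, by Heath-Brown and Testa \cite{HT}. What we need beyond these works is control of the size of every object as the degree grows.

\subsection{Conventions}\label{sec:conv}
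``Polynomial time'' means expected polynomial time, with output of polynomially bounded size. The degree of a number field counts towards the size of the input. We use the following polynomial time algorithms without further comment.
\begin{enumerate}
\item Linear algebra over $\Z$, LLL reduction, and factoring polynomials over finite fields and number fields. These give composita, fixed fields and the groups of Galois extensions \cite{Lenstra}.
\item Enlarging an order in a semisimple $\Q$-algebra so that it is maximal at a given prime $p$ \cite{IR}. This gives the primes above $p$, decomposition groups, local square classes and Hilbert symbols.
\item Computing $\OO_F$, given a finite set of primes that includes those ramified in $F$ \cite{BL}.
\end{enumerate}
For $F$ of bounded degree the class group and units can be computed in time polynomial in $|\Delta_F|$; see \cite[Section 5]{Lenstra}.

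We put $\omega(F)=[F:\Q]+\log|\Delta_F|$. Relative to an LLL-reduced basis of $\OO_F$, the field has a description of size $\omega(F)^{O(1)}$, and an element of logarithmic height $t$ has size $(\omega(F)+t)^{O(1)}$. We always use such bases when $\OO_F$ is known.

The letter $\Sigma$ denotes a finite set of rational primes containing $2$, given as part of the input. ``Outside $\Sigma$'' means at all primes not above $\Sigma$. An element of $F^\times$ is \emph{factored} if we know such a set outside which it is a unit. If $L/K$ is Galois and unramified outside $\Sigma$ then by \cite[Section 1.4]{Serre}
\begin{equation}\label{eqn:disc}
\frac{\log|\Delta_L|}{[L:\Q]}\le\sum_{p\in\Sigma}\log p+\log[L:K]+O(1).
\end{equation}

\section{Sampling prime elements}\label{sec:primes}

The numbers we meet are too large to factor. We therefore arrange for them to be prime. In the next lemma $\OO_F$ need not be known.

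\begin{Lemma}\label{lem:sample}
Assume GRH. Suppose given a number field $F$ of degree $d$, a lattice $\Lambda\subset F$, an element $z_0\in F$, a sign at each real place, a positive integer $M$, and the norm of a fractional ideal $\fa$, such that
\begin{enumerate}
\item $z_0\in\fa$ and $M\fa\subset\Lambda\subset\fa$,
\item $z\fa^{-1}$ is coprime to $M$ for all $z\in z_0+\Lambda$, and
\item $M$ is divisible by every prime $p\le 2+(\log|\Delta_F|)^3$.
\end{enumerate}
Then in polynomial time we can find $z\in z_0+\Lambda$, with the given signs, such that $z\fa^{-1}$ has prime norm.
\end{Lemma}

\begin{proof}
Let $Z\ge2$ be the size of the input. Choose $Y$ so that $X=Y^d/N\fa$ is about $\exp(Z^c)$, where $c$ is a large constant. For $z\in F\otimes\R$ put $\|z\|^2=\sum_{v\mid\infty}|z|_v^2$. Let $w(z)=\exp(-\|z\|^2/Y^2)$ if $z$ has the given signs, and $w(z)=0$ otherwise.

We fix a coset of $M\fa$ in $z_0+\Lambda$, and sum over $z$ in this coset. Put $n_v=[F_v:\R]$. Let $\chi$ run over the Hecke characters modulo $M$ satisfying $\chi((z))=\prod_v|z|_v^{in_vt_v}$ for totally positive $z\equiv1\pmod M$, where the $t_v=t_v(\chi)$ are real and $\sum n_vt_v=0$. We apply Mellin inversion at each infinite place, Poisson summation over the totally positive units congruent to $1$ mod $M$, and orthogonality of ray class characters. For any function $g$ on ideals of at most logarithmic growth this gives Hecke's formula
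\[ \sum_z g(z\fa^{-1})w(z)=\kappa\sum_\chi\frac{u_\chi}{2\pi i}\int_{(2)}L_g(s,\chi)\prod_{v\mid\infty}\Gamma\Big(\frac{n_v(s-it_v)}{2}\Big)X^s\,ds. \]
Here $L_g(s,\chi)=\sum_{(\fb,M)=1}g(\fb)\chi(\fb)N\fb^{-s}$, the constant $\kappa>0$ is independent of $g$ and $Y$, and $|u_\chi|=1$ with $u_1=1$.

We take $g=1$, and also $g=g_1$, where $g_1(\fb)=\log N\fb$ if $N\fb$ is prime and $g_1(\fb)=0$ otherwise. Under GRH the only pole of either series in $\operatorname{Re}s\ge3/4$ is at $s=1$ with $\chi=1$. The residues are respectively
\[ \rho=\operatorname{Res}_{s=1}\zeta_F(s)\prod_{\fp\mid M}(1-N\fp^{-1})\qquad\text{and}\qquad 1. \]
At $s=3/4+it$ both series are bounded by $\exp(Z^{O(1)})\prod_v(2+|t-t_v|)^2$. This follows from the convexity bound for $L$ and the GRH bound for $L'/L$ \cite[Chapter 5]{IK}.

The ray class number is at most $\exp(Z^{O(1)})$. The logarithmic lattice of our units contains a maximal independent set of vectors of length at most $\exp(Z^{O(1)})$. So the vectors $(t_v)$, which lie in its dual, are separated by at least $\exp(-Z^{O(1)})$. Since the gamma factors decay exponentially, moving the contour to $\operatorname{Re}s=3/4$ gives
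\begin{equation}\label{eqn:sums}
\sum_zw(z)=\kappa'X(\rho+\varepsilon),\qquad\sum_zg_1(z\fa^{-1})w(z)=\kappa'X(1+\varepsilon'),
\end{equation}
where $\kappa'>0$ and $|\varepsilon|,|\varepsilon'|\le\exp(Z^{O(1)})X^{-1/4}$. These errors are small if $c$ is large.

Under GRH, Bach \cite{Bach} shows that for $B\ge2$
\[ \log\operatorname{Res}_{s=1}\zeta_F(s)=\sum_{p<B}\log\Big(1-\frac1p\Big)-\sum_{N\fp<B}\log\Big(1-\frac1{N\fp}\Big)+O\Big(\frac{\log(|\Delta_F|B^d)}{\sqrt B}\Big). \]
By (iii) it follows that $\rho=O(1)$.

If $\|z\|>YX^{1/d}$ then $g_1(z\fa^{-1})w(z)\le X^{-1}w(z/\sqrt2)$. By the first formula in \eqref{eqn:sums}, with $\sqrt2Y$ in place of $Y$, these terms are negligible. For the other terms $g_1\le2\log X$. So in each coset the elements with $\|z\|\le YX^{1/d}$ and $N(z\fa^{-1})$ prime carry a proportion $\gg1/\log X$ of the total weight.

To sample, we draw a real vector with density proportional to $w$ and round it to $z_0+\Lambda$ using the given basis. The basis vectors are exponentially shorter than $Y$, so the resulting distribution is exponentially close to the one weighted by $w$. We test each sample for primality, and succeed after $O(\log X)$ trials on average.
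\end{proof}

\begin{Corollary}\label{cor:sample}
Assume GRH. Suppose given $\OO_F$, a fractional ideal $\fa$, and elements $t_v\in F_v^\times$ for finitely many places $v$, with $\ord_vt_v=\ord_v\fa$ when $v$ is finite. Then in polynomial time we can find $t\in F^\times$ such that each $t/t_v$ is a square in $F_v$, and $t\fa^{-1}$ is a known prime ideal distinct from these places.
\end{Corollary}

\begin{proof}
Let $M$ be $4$ times the product of the primes in (iii) and the primes below the given places. Take $\Lambda=M\fa$ and choose $z_0$ by the Chinese remainder theorem.
\end{proof}

\section{Conics and embedding problems}\label{sec:conics}

We assume GRH from now on. In this section every field comes with its ring of integers and its ramified primes. We write $\Split(F)$ for the following problem: given a maximal order $\OO$ in a quaternion algebra $B$ that is isomorphic to $M_2(F)$, find a zero divisor in $B$.

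\subsection{Reduction}
The next lemma is what stops the sizes growing as we recurse.

\begin{Lemma}\label{lem:reduce}
Consider an instance of $\Split(F)$.
\begin{enumerate}
\item In polynomial time we can either solve it, or find a $\Z$-basis of $\OO$ in which the multiplication and the action of $\OO_F$ have size $\omega(F)^{O(1)}$.
\item Given any zero divisor, in polynomial time we can find one whose co-ordinates in that basis have size $\omega(F)^{O(1)}$.
\item If $[F:\Q]$ is bounded then we can solve it in time polynomial in $|\Delta_F|$ and the size of the input.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $d=[F:\Q]$. By extracting square roots we compute numerically an isomorphism $B\otimes\R\cong\prod_{v\mid\infty}M_2(F_v)$. We use the Euclidean norm on matrix entries. Throughout, LLL is applied to sufficiently accurate rational approximations to the Gram matrices.

(i) Since $\OO$ is maximal its covolume is $2^{O(d)}|\Delta_F|^2$. We compute a reduced basis. If one of its vectors is a zero divisor we are done. Otherwise each has non-zero integral reduced norm, and so has length at least $1$. The product of the lengths is at most $2^{O(d^2)}|\Delta_F|^2$, so this bounds each length. Cramer's rule then bounds the structure constants.

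(ii) A zero divisor $e$ has rank one at each place. Choosing a non-zero column at each place identifies $\OO e$ with an $\OO_F$-lattice $\Lambda$ in $(F\otimes\R)^2$. By maximality $\OO=\End_{\OO_F}(\Lambda)$. The lattice $\Lambda^\vee=\operatorname{Hom}_{\OO_F}(\Lambda,\OO_F)$ consists of row vectors, and the product of the covolumes of $\Lambda$ and $\Lambda^\vee$ is $2^{O(d)}|\Delta_F|^2$. So LLL finds non-zero $x\in\Lambda$ and $y\in\Lambda^\vee$ with $\|x\|\,\|y\|\le2^{O(d)}|\Delta_F|^{1/d}$. Then $xy\in\OO$ is a zero divisor of at most this length, and Cramer's rule bounds its co-ordinates.

(iii) The proof of (ii) shows that there is a zero divisor with co-ordinates $O(|\Delta_F|^{O(1)})$. We search for it.
\end{proof}

\subsection{Isotropic vectors}

\begin{Definition}
An $\OO_F$-lattice $\Lambda$ in a non-degenerate quadratic space $(V,q)$ is \emph{good outside $\Sigma$} if at each prime outside $\Sigma$ some scalar multiple of $q$ is unimodular on $\Lambda$.
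\end{Definition}

\begin{Lemma}\label{lem:iso}
Suppose given an isotropic space $(V,q)$ over $F$ of dimension $m\le6$, and a lattice $\Lambda$ that is good outside $\Sigma$. Then we can find an isotropic vector in polynomial time using at most $m-2$ calls to $\Split(F)$.
\end{Lemma}

\begin{proof}
If $m=2$ we extract a square root. In general we stop as soon as we meet an isotropic vector.

\smallskip\noindent\emph{Step 1. We scale and diagonalise $q$ so that its coefficients are factored.} By Corollary~\ref{cor:sample} we may scale $q$ so that $q(\Lambda)$ generates a prime ideal. After enlarging $\Sigma$, the form $q$ is integral on $\Lambda$ and unimodular outside $\Sigma$. It suffices to find $z\in\Lambda$ with $q(z)$ factored, since we can then enlarge $\Sigma$ again and repeat with $\Lambda\cap z^\perp$. There are at most six repetitions.

Let $b$ be the bilinear form of $q$, and choose $v_1\ne0$ in $V$. Write $\Lambda\cap Fv_1=\fb v_1$ and $\fc=b(v_1,\Lambda)$. Then $\fb\fc$ is trivial outside $\Sigma$. Choose $v_2\in\fc^{-1}\Lambda$ with $b(v_1,v_2)=1$. Let $W$ be the span of $v_1$ and $v_2$, and $\Lambda_W=\Lambda\cap W$. The ideal $\fn$ generated by $q(\Lambda_W)$ is integral and contains $2\fb\fc$, so it is trivial outside $\Sigma$. If $\dim W=1$ we take $z=tv_1$ with $t\fb^{-1}$ prime.

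Otherwise we may suppose that $W$ is an anisotropic plane. We identify it with a quadratic extension $F_1$ of $F$, so that $q=q(v_1)N_{F_1/F}$. Let $\fa=\Lambda_W\OO_{F_1}$. If $q(z)$ generates $\fn$ at $\fp$, where $z\in\Lambda_W$, then the elements of $z^{-1}\Lambda_W$ have $\fp$-integral norm and trace, and so $z$ generates $\fa$ above $\fp$. Therefore
\[ q(v_1)N_{F_1/F}(\fa)=\fn. \]
Although we do not know $\OO_{F_1}$, this determines $N\fa$. So we can compute the integer $|\operatorname{disc}\Lambda_W|/N\fa^2=[\fa:\Lambda_W]^2|\Delta_{F_1}|$. Multiplying it by enough small primes gives an integer $M_1$ that satisfies Lemma~\ref{lem:sample}(iii) for $F_1$.

Let $x_i$ run over a $\Z$-basis of $\Lambda_W$ and its pairwise sums. The ideals $q(x_i)\fn^{-1}$ generate $\OO_F$. By taking greatest common divisors we write $M_1\OO_F$ as a product of pairwise coprime ideals, the $i$th of which is coprime to $q(x_i)\fn^{-1}$. The Chinese remainder theorem then gives $z_0\in\Lambda_W$ with $q(z_0)\fn^{-1}$ coprime to $M_1$. We apply Lemma~\ref{lem:sample} in $F_1$ to $z_0+M_1\Lambda_W$, with $M=M_1^2$. It returns $z$ with $q(z)\fn^{-1}$ of prime norm, as required.

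\smallskip\noindent\emph{Step 2. We solve a diagonal form with factored coefficients.} If $m=3$ then $q$ is similar to the reduced norm on the trace zero part of a split quaternion algebra. This algebra has an order with factored discriminant, so we can compute a maximal order and call $\Split(F)$. The left ideal generated by a zero divisor contains a non-zero element of trace zero, and this is an isotropic vector.

If $m\ge4$ we follow the proof of the Hasse--Minkowski theorem. Write $q=f\perp-g$ with $f$ binary, and let the coefficients be units outside $\Sigma$. At each real place, and each place $v$ above $\Sigma$, the forms $f$ and $g$ represent a common element $t_v\in F_v^\times$. A binary form represents a coset of a subgroup of index at most $2$ in $F_v^\times/F_v^{\times2}$. At a finite place a form of larger dimension misses at most one square class. So at least a quarter of the square classes are suitable, and we find one by random trial.

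Corollary~\ref{cor:sample} gives $t\in F^\times$ in these classes, which is a unit outside $\Sigma$ and one known prime $\fp$. The forms $f\perp\langle-t\rangle$ and $g\perp\langle-t\rangle$ are isotropic at every place except possibly $\fp$. They are also isotropic at $\fp$: by Hilbert reciprocity for a ternary form, and because $g$ is unimodular at $\fp$ if $\dim g\ge3$. We solve both by induction and combine the solutions. This takes $1+(m-3)$ calls.
\end{proof}

\subsection{Quadratic extensions}

\begin{Proposition}\label{prop:step}
Let $F/F'$ be a quadratic extension. Then $\Split(F)$ can be solved in polynomial time using at most eight calls to $\Split(F')$.
\end{Proposition}

\begin{proof}
Write $F=F'(\sqrt\delta)$, with non-trivial automorphism $\sigma$. Let $\Sigma$ be the set of primes dividing $2\Delta_F$, and $V\subset B$ the space of elements of trace zero. We regard $V$ as a $6$-dimensional space over $F'$, with quadratic form
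\[ \varphi(x)=\big(\nrd(x)-\sigma\nrd(x)\big)/\sqrt\delta. \]
The lattice $\OO\cap V$ is good outside $\Sigma$ for $\varphi$, since at these primes it is unimodular for $\nrd$ and $F/F'$ is unramified. Since $B$ is split, $(V,\nrd)$ is the sum of a hyperbolic plane and $\langle-1\rangle$. So $\varphi$ is hyperbolic.

If $x$ is isotropic then $x^\perp/F'x$ is again hyperbolic, and its induced lattice is good outside $\Sigma$. So Lemma~\ref{lem:iso} finds a totally isotropic $3$-dimensional subspace $W$ using $4+2+0$ calls. The reduced norm takes values in $F'$ on $W$.

Suppose that $W$ contains both $x\ne0$ and $\sqrt\delta x$. Then $\nrd((1+\sqrt\delta)x)$ and $\nrd(x)$ both lie in $F'$. This forces $\nrd(x)=0$, and we are done. Otherwise $V=W\otimes_{F'}F$. Two vectors in an orthogonal basis of $W$ then generate a quaternion algebra $B'$ over $F'$ with $B=B'\otimes_{F'}F$. Let $*$ be the anti-automorphism of $B$ that acts as quaternion conjugation on $B'$ and as $\sigma$ on $F$. Its fixed space $B^+$ has dimension $4$ over $F'$, and $\nrd$ is an $F'$-valued quadratic form on it.

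This form is isotropic. Indeed if $e\in B$ is a zero divisor then $e^*Be$ is a $*$-stable $F$-line on which $\nrd$ vanishes, and it contains a non-zero fixed vector by Hilbert's Theorem 90.

The lattice $J=\OO\,\OO^*$, spanned by the products $xy^*$ with $x,y\in\OO$, is stable under $*$. It is a left ideal for the maximal order $\OO$, and so is locally principal. Hence $\nrd$ on $J$ is locally a scalar multiple of the determinant on $M_2$. Outside $\Sigma$, Galois descent for the unramified extension $\OO_F/\OO_{F'}$ gives $J=(J\cap B^+)\otimes\OO_F$. Therefore $J\cap B^+$ is good outside $\Sigma$. Lemma~\ref{lem:iso} finds an isotropic vector in $B^+$ with two more calls, and this is a zero divisor.
\end{proof}

\begin{Corollary}\label{cor:tower}
Suppose given a tower of quadratic extensions $F_0\subset F_1\subset\dots\subset F_j=F$, with $[F_0:\Q]$ bounded. Then $\Split(F)$ can be solved in time polynomial in $\omega(F)$, $|\Delta_{F_0}|$ and the size of the input.
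\end{Corollary}

\begin{proof}
We apply Proposition~\ref{prop:step} recursively, and use Lemma~\ref{lem:reduce}(iii) over $F_0$. Every instance is first reduced by Lemma~\ref{lem:reduce}(i), and every answer is reduced by Lemma~\ref{lem:reduce}(ii) before it is returned. So below the top level the inputs, the answers and the work at each node are bounded by one fixed polynomial in $\omega(F)$, whatever the depth. There are at most $8^j=[F:F_0]^3$ leaves.
\end{proof}

\subsection{Central embedding problems}

\begin{Proposition}\label{prop:embed}
Let $F$ be as in Corollary~\ref{cor:tower}. Let $L/F$ be a Galois extension whose group $G$ is a $2$-group, with $L/\Q$ unramified outside $\Sigma$. Let $c\in Z^2(G,\{\pm1\})$ be a cocycle whose image in the Brauer group of $F$ is trivial. Then in time polynomial in $|\Delta_{F_0}|$ and the size of the input we can find $\alpha\in L^\times$ such that
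\begin{enumerate}
\item $L(\sqrt\alpha)/F$ is Galois, and $c$ inflates to a coboundary on its Galois group,
\item $L(\sqrt\alpha)/\Q$ is unramified outside $\Sigma$ and one further known prime.
\end{enumerate}
\end{Proposition}

\begin{proof}
Choose subgroups $1=G_0\subset G_1\subset\dots\subset G_m=G$, each of index $2$ in the next. The crossed product $A_j=\bigoplus_{\sigma\in G_j}Lu_\sigma$ defined by $c$ is a split central simple algebra over $L^{G_j}$. Its simple module has dimension $1$ over $L$. To give this module, with a basis vector, is to give $b_\sigma\in L^\times$ satisfying
\begin{equation}\label{eqn:b}
b_\sigma\,\sigma(b_\tau)=c(\sigma,\tau)\,b_{\sigma\tau}\qquad(\sigma,\tau\in G_j).
\end{equation}
We solve these equations by induction on $j$.

Given a solution for $G_j$, the induced module $V=A_{j+1}\otimes_{A_j}L$ is the sum of two simple modules. So $\End_{A_{j+1}}(V)$ is a split quaternion algebra over $L^{G_{j+1}}$. The order $\bigoplus\OO_Lu_\sigma$ is Azumaya outside $\Sigma$. The endomorphism ring of any lattice in $V$ stable under this order is therefore maximal outside $\Sigma$. We enlarge it to a maximal order and apply Corollary~\ref{cor:tower}. The image of the resulting zero divisor is a simple submodule of $V$, which solves \eqref{eqn:b} for $G_{j+1}$.

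Before continuing we reduce the solution. Since $b_\sigma^2$ is a $1$-cocycle we can find $\alpha\in L^\times$ with $\sigma(\alpha)/\alpha=b_\sigma^2$. The ideal $\fb=\sum_\sigma b_\sigma\OO_L$ satisfies $b_\sigma\sigma(\fb)=\fb$. Let $d=[L:\Q]$. By LLL we find $x\ne0$ in $\fb$ with
\[ |\alpha x^2|_w\le2^{O(d)}\big(|\Delta_L|\,|N\alpha|\,N\fb^2\big)^{1/d} \]
at every infinite place $w$. The element $x_\sigma=b_\sigma\sigma(x)$ lies in $\fb$. It satisfies the same bounds, because $\alpha x_\sigma^2=\sigma(\alpha x^2)$. Hence $x_\sigma/x$ has absolute logarithmic height at most $O(d)+\frac1{2d}\log|\Delta_L|$. These quotients also satisfy \eqref{eqn:b}, and we use them in place of the $b_\sigma$. So the sizes do not grow with $j$.

At the end we have $b_\sigma$, $\alpha$ and $\fb$ for $G$. Since $\sigma(\alpha)/\alpha$ is a square, $L(\sqrt\alpha)/F$ is Galois. The cochain $\sigma\mapsto\sigma(\sqrt\alpha)/(b_\sigma\sqrt\alpha)$ takes values in $\{\pm1\}$ and has coboundary $c$. This proves (i). The ideal $\alpha\fb^2$ is $G$-invariant, so its part outside $\Sigma$ comes from an ideal $\fc$ of $F$. We choose $t\in F^\times$ with $t\fc$ prime and replace $\alpha$ by $t\alpha$. This preserves (i) and gives (ii).
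\end{proof}

\section{Higher descents}\label{sec:descent}

Let $S$ consist of the primes dividing $2\Delta_KN_{K/\Q}(\Delta)$, together with a fixed set of primes whose factors generate the class group of $K$. Let $n$ be a power of $2$. We abbreviate $\Sel_n(E/K)$ to $\Sel_n$. We write $\delta$ for the Kummer maps, and $\iota$ for the map on cohomology induced by $E[2]\subset E[2n]$.

We represent a class $\xi\in H^1(K,E[n])$ by a cocycle on $\Gal(L/K)$, where $L$ is the field cut out by $E[n]$ and the cocycle. Then $[L:K]\le n^6$. If $\xi$ is unramified outside a known set $\Sigma\supset S$ then we can compute $\OO_L$. By \eqref{eqn:disc} we can then store $\xi$ in space polynomial in $n$, $\log H$ and $\sum_{p\in\Sigma}\log p$, however it was first obtained. We do this after every operation. Classes are added and compared in a compositum. In particular each element of $\Sel_n$ has size $(n\log H)^{O(1)}$.

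In this section polynomial time includes a factor $D^{O(1)}$.

\subsection{Lifting a Selmer class}

\begin{Lemma}\label{lem:lift}
Given $\xi\in\Sel_n$, in polynomial time we can find $\xi'\in H^1(K,E[2n])$ that maps to $\xi$ and is unramified outside $S$ and at most three further known primes.
\end{Lemma}

\begin{proof}
Let $L$ be the field cut out by $E[2n]$ and $\xi$, and let $G=\Gal(L/K)$. Lifting $\xi$ to a cochain with values in $E[2n]$ and taking the coboundary gives $c\in Z^2(G,E[2])$. Locally $\xi$ comes from a point of $E$, and so lifts. Hence $c$ is trivial in $H^2(K_v,E[2])$ for every $v$.

Let $e$ be a point of order $2$. Its stabiliser $G_e=\Gal(L/K(e))$ is a $2$-group. Pairing $c$ with $e$ under the Weil pairing gives $c_e\in Z^2(G_e,\{\pm1\})$. Its Brauer class is everywhere locally trivial, and therefore trivial. We apply Proposition~\ref{prop:embed} with $F=K(e)$. For the base field $F_0$ we take $K$ if $E(K)[2]\ne0$, and $K(e)$ otherwise.

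We do this for one point $e$ in each Galois orbit. Let $L'$ be the normal closure over $K$ of the compositum of the fields $L(\sqrt{\alpha})$ obtained. Then $[L':L]\le8$. The Weil pairing makes $E[2]$ a direct summand of the module of maps $E[2]\setminus\{0\}\to\{\pm1\}$. So by Shapiro's lemma $c$ becomes a coboundary on $\Gal(L'/K)$. We find a cochain with this coboundary by linear algebra, and subtract it from our lift of $\xi$.
\end{proof}

\subsection{Testing for local solubility}
Let $R=K[\theta]$ be the \'etale algebra defined by $\theta^3+a_4\theta+a_6=0$. As usual $H^1(K,E[2])$ is the kernel of the norm $R^\times/R^{\times2}\to K^\times/K^{\times2}$, and $\delta(P)=x(P)-\theta$ for $2P\neq 0$.

\begin{Lemma}\label{lem:local}
Given $\xi\in H^1(K,E[n])$ and a place $v$, we can decide in polynomial time whether $\xi_v\in\delta(E(K_v))$.
\end{Lemma}

\begin{proof}
The group $E(K_v)/2E(K_v)$ has known and bounded order. We first find generators $P_i$ with $x(P_i)\in K$. This is a standard part of $2$-descent (see \cite{Stoll}), and is immediate at an infinite place. We recall why it takes polynomial time at a finite place with uniformiser $\pi$.

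For each root $\theta_l$ of the cubic let $x_l\in K_v$ be a closest point to $\theta_l$, computed to $O(1+\ord_v\Delta)$ digits. Translating by a point of the formal group shows that each coset contains a point with $x=x_l+\pi^ju$, where $u$ is a unit, $|j|\ll1+\ord_v\Delta$, and $x_l$ is the closest of $x_1,x_2,x_3$ to $x$. Then $|x-\theta_i|\ge|\pi^j|$ for all $i$. So the square class of $x-\theta$ depends only on $l$, $j$ and $u$ mod $4\pi$. This class determines whether $x$ lifts to $E(K_v)$, and if so in which coset. For odd $v$ it is determined by the quadratic characters of the values at $u$ of at most three distinct irreducible polynomials over the residue field. By Weil's bound each class that occurs does so for a proportion $\gg1$ of all $u$. So random choices of $(l,j,u)$ find the $P_i$.

The $P_i$ also generate $E(K_v)/nE(K_v)$. Adjoining their $n$-division points to the field of $\xi$ gives a Galois extension of $K$ of degree $n^{O(1)}$. We restrict to a decomposition group at $v$, and test by linear algebra whether $\xi$ is in the span of the $\delta(P_i)$ and the coboundaries.
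\end{proof}

\subsection{Computing the Selmer group}

\begin{Lemma}\label{lem:U}
Given $\Sigma\supset S$, in polynomial time we can compute a basis for the group $U_\Sigma$ of classes in $H^1(K,E[2])$ unramified outside $\Sigma$.
\end{Lemma}

\begin{proof}
It suffices to find, for each factor $F$ of $R$, a basis for the group $F(\Sigma,2)$ of square classes with even valuation outside $\Sigma$. If $[F:K]=1$ or $3$ we use the class group and units. The class of each prime above $\Sigma$ is found by LLL, which moves it to an ideal of norm $O(|\Delta_F|^{1/2})$.

Suppose $[F:K]=2$. The kernel of the norm $F(\Sigma,2)\to K(\Sigma,2)$ is the image of $K(\Sigma,2)$. Using Hilbert symbols we find a basis for the subgroup of $K(\Sigma,2)$ consisting of norms from $F^\times$. For each basis element $b$ we solve $N(x)=b$ by a call to $\Split(K)$. Outside $\Sigma$ the ideal $(x)$ is a square times an ideal of $K$, which we find as a greatest common divisor. By our choice of $S$ we can remove this ideal by scaling $x$ by an element of $K^\times$. Then $x\in F(\Sigma,2)$, and these elements complete the basis.
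\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
We start from $\Sel_1=0$. Suppose we know the order of $\Sel_n$ and generators $\xi_1,\dots,\xi_g$. We lift them to $\xi_1',\dots,\xi_g'$ by Lemma~\ref{lem:lift}, and let $\Sigma$ be $S$ together with the new primes.

The image of $\xi_i'$ in $H^1(K_v,E)$ is killed by $2$, so it lies in
\[ H^1(K_v,E)[2]=H^1(K_v,E[2])/\delta(E(K_v)). \]
To compute it we run over the boundedly many classes in $H^1(K_v,E[2])$. We represent each by a global class $\eta$ using weak approximation in $R$, and apply Lemma~\ref{lem:local} to $\xi_i'-\iota\eta$. We thus compute the homomorphism
\[ \Phi:\Z^g\times U_\Sigma\longrightarrow\bigoplus_vH^1(K_v,E)[2];\qquad(m,\eta)\mapsto\sum_i m_i\xi_i'+\iota\eta, \]
where $v$ runs over the infinite places and those above $\Sigma$.

We claim that $\Sel_{2n}$ is the image of $\ker\Phi$ in $H^1(K,E[2n])$. An element of this image is locally soluble at the listed places. At the others it is unramified, and so again locally soluble. Conversely any element of $\Sel_{2n}$ maps to some $\sum m_i\xi_i$, and so equals $\sum m_i\xi_i'+\iota\eta$ for some $\eta$. Outside $\Sigma$ inertia acts trivially on $E[2n]$, so $\eta\in U_\Sigma$. This proves the claim.

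The intersection of $\ker\Phi$ with $U_\Sigma$ is $\Sel_2$. The projection of $\ker\Phi$ to $\Z^g$ contains $2\Z^g$, and its index $I$ is the index of the image of $\Sel_{2n}$ in $\Sel_n$. Linear algebra mod $2$ therefore gives $g+\nu$ generators for $\Sel_{2n}$, and
\begin{equation}\label{eqn:order}
\#\Sel_{2n}=\frac{\#\iota(\Sel_2)\cdot\#\Sel_n}{I}.
\end{equation}
The kernel of $\iota$ is $E(K)[n]/2E(K)[2n]$, which we read off from the Galois action. The new generators are unramified outside $S$, so we discard $\Sigma$ and store them in reduced form. Finally $\nu\le\dim U_S\ll\log H$, so we never have more than $O(\log n\log H)$ generators.
\end{proof}

\section{Searching for points}\label{sec:search}

\subsection{Local height bounds}
Let $n\ge2$ and $m=n^2$. Let $\xi\in\Sel_n$ be given by a cocycle on $\Gal(L/K)$. We do not compute equations for the covering curve. Instead we use the \'etale $K$-algebra of dimension $m$
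\[ A=\{a:E[n]\to L\ \mid\ \sigma(a(e))=a(\sigma e+\xi_\sigma)\text{ for all }\sigma,e\}. \]
It is a product of subfields of $L$. Its ring of integers $\OO_A$ is a lattice of rank $dm$, where $d=[K:\Q]$. Put $\|a\|^2=\sum_{\phi:A\to\C}|\phi(a)|^2$. By \eqref{eqn:disc} the covolume of $\OO_A$ is at most $(nH)^{O(m)}$.

For $a\in\OO_A$ define a function on $E$ by
\[ f_a(Q)=\sum_{e\in E[n]}a(e)\,x(Q+e). \]
If $a\ne0$ then $f_a$ has a pole, so it is non-zero. Its degree is at most $2m$. If $P\in E(K)$ has $\delta(P)=\xi$ then there is $Q\in E(L)$ with
\begin{equation}\label{eqn:Q}
nQ=P,\qquad\sigma Q-Q=\xi_\sigma\quad\text{for all }\sigma.
\end{equation}

\begin{Lemma}\label{lem:height}
If $P\ne0$ and $Q$ satisfy \eqref{eqn:Q} then $f_a(Q)\in K$, and
\[ |f_a(Q)|_v\le\max(1,|x(P)|_v)\times\begin{cases}1&\text{if $v$ is finite},\\ n^5H\|a\|&\text{if $v$ is infinite}.\end{cases} \]
\end{Lemma}

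\begin{proof}
The Galois group permutes the terms of $f_a(Q)$. For any point $Q'$ with $x(2Q')=x'$, the co-ordinate $x(Q')$ is a root of
\[ X^4-4x'X^3-2a_4X^2-(8a_6+4a_4x')X+a_4^2-4a_6x'. \]
At a finite place this gives $|x(Q')|\le\max(1,|x'|)$. At an infinite place it gives $|x(Q')|\le8\max(H,|x'|)$, since the roots of $X^4+\sum c_iX^{4-i}$ are at most $2\max|c_i|^{1/i}$. We apply this $\log_2n$ times to each of the $n^2$ points $Q+e$.
\end{proof}

\subsection{The lattice search}

\begin{Proposition}\label{prop:search}
Given $\xi\in\Sel_n$ and $T\ge0$, we can find all $P\in E(K)$ with $\delta(P)=\xi$ and $h(P)\le T$ in time
\[ (n\log H)^{O(1)}\exp\big(O\big((T+\log H)/n^2\big)\big). \]
\end{Proposition}

\begin{proof}
Let $\ell$ be the least prime not in $S$ with $\log\ell\ge c\,(1+(T+\log H)/m)$, where $c$ is a large constant. For each place $v\mid\ell$ of $K$ choose a place $w$ of $L$ above it, with Frobenius element $\sigma_w$ and residue fields $k_v\subset k_w$. If $Q$ satisfies \eqref{eqn:Q} then its reduction $Q_w\in E(k_w)$ satisfies
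\[ nQ_w\in E(k_v),\qquad\sigma_wQ_w-Q_w=\xi_{\sigma_w}. \]
We list the solutions by dividing the points of $E(k_v)$ by $n$, and loop over the $(n\ell)^{O(1)}$ choices for the tuple $(Q_w)_{v\mid\ell}$.

Fix such a tuple. For each $v$ parametrise the residue disc of $nQ_w$ by a point $P(t)\in E(\OO_v[[t]])$, with $t\in\ell\OO_v$. If $nQ_w=0$ we take $t=-x/y$. Multiplication by $n$ is \'etale at $w$. So there is a unique $Q(t)\in E(\OO_w[[t]])$ that reduces to $Q_w$ and has $nQ(t)=P(t)$. By uniqueness $\sigma_wQ(t)=Q(t)+\xi_{\sigma_w}$. Put $u(t)=1/x(P(t))$ if $nQ_w=0$, and $u(t)=1$ otherwise. Then
\[ u(t)f_a(Q(t))=\sum_{j\ge0}c_{v,j}(a)\,t^j \]
has integral coefficients. They are fixed by $\sigma_w$, so each $c_{v,j}$ is a linear map $\OO_A\to\OO_v$.

The conditions
\[ c_{v,j}(a)\equiv0\pmod{\ell^{m-j}}\qquad(v\mid\ell,\ 0\le j<m) \]
define a sublattice of $\OO_A$ of index at most $\ell^{dm(m+1)/2}$. In it LLL finds $a\ne0$ with
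\[ \|a\|\le2^{dm}\ell^{(m+1)/2}(nH)^{O(1)}. \]
Suppose $P\ne0$ has $h(P)\le T$, and $Q$ satisfies \eqref{eqn:Q} and reduces to our tuple. Then $|f_a(Q)|_v\le|\ell|_v^m\max(1,|x(P)|_v)$ for all $v\mid\ell$. If $f_a(Q)\ne0$ then Lemma~\ref{lem:height} and the product formula give
\[ \ell^m\le n^5H\|a\|\,e^T\le2^{dm}\ell^{(m+1)/2}(nH)^{O(1)}e^T. \]
Since $m\ge4$ this contradicts our choice of $\ell$. So $f_a(Q)=0$.

We find the zeros of $f_a$ in $E(L)$ by factoring a polynomial over $L$. For each zero $Q$ we test whether $nQ$ is one of the required points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
Take the power of $2$ with $n^2\le T+\log H<4n^2$, and compute $\Sel_n$. By \eqref{eqn:order} it has at most $n^\nu$ elements. We list them by adjoining one generator at a time, and apply Proposition~\ref{prop:search} to each.
\end{proof}

\section{Computing the Mordell--Weil group}\label{sec:mw}

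To keep the rank out of the exponent we sample the Selmer group instead of listing it.

\subsection{The Mordell--Weil lattice}
We normalise the canonical height so that $\hh-h=O(\log H)$; see \cite{Silverman}. Let $\Lambda=E(K)/E(K)_{\rm tors}$, a lattice of rank $r\le\nu$ with length function $\hh^{1/2}$ and covolume $\Reg^{1/2}$. Since $\nu\ll\log H$, counting $x$-co-ordinates gives an explicit bound $N=H^{O(1)}$ for the number of $P\in E(K)$ with $\hh(P)\le4\nu$.

\begin{Lemma}\label{lem:lattice}
\begin{enumerate}
\item Every subgroup of $\Lambda$ has covolume at least $1/N$ in its real span.
\item At least $n^r/(N\Reg^{1/2})$ classes in $\Lambda/n\Lambda$ contain a vector of length at most $n\sqrt\nu$.
\item $\Lambda$ is generated by vectors of length at most $\nu^2N\Reg^{1/2}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By averaging over translates of $[0,t]^j$, a lattice in $\R^j$ of covolume $V$ has at least $t^j/V$ points in $[-t,t]^j$. Taking $t=1$ proves (i). Taking $t=n$ gives at least $n^r/\Reg^{1/2}$ vectors of length at most $n\sqrt\nu$. Two of these in the same class differ by $nP$ with $\hh(P)\le4\nu$. This proves (ii).

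A primitive vector $\phi$ in the dual lattice has length $\operatorname{covol}(\ker\phi)/\Reg^{1/2}$, which is at least $1/(N\Reg^{1/2})$ by (i). By the transference theorem \cite{Ban} the last successive minimum $\lambda_r$ of $\Lambda$ is at most $rN\Reg^{1/2}$. Every lattice is generated by its vectors of length at most $r\lambda_r$. This proves (iii).
\end{proof}

\subsection{The algorithm}
The saturation test in Step (iv) is that of Siksek \cite{Siksek}.

\begin{Algorithm}\label{alg:mw}
{\tt MordellWeilGroup(E)}\\
{\tt INPUT:} An elliptic curve $E/K$.\\
{\tt OUTPUT:} The rank and generators of $E(K)$.
\begin{enumerate}
\item Factor $N_{K/\Q}(\Delta)$ by trial division. Compute $\nu$, and find $E(K)_{\rm tors}$ by a direct search. Set $n=2$.
\item Compute $\Sel_n$ and $\Sel_{2n}$. Set $\Gamma=E(K)_{\rm tors}$.
\item Repeat the following $n$ times. Choose $\xi\in\Sel_n$ uniformly at random. Run Proposition~\ref{prop:search} with $T=(\sqrt\nu+1)^2n^2+O(\log H)$, large enough to find all points above $\xi$ with $\hh\le(\sqrt\nu+1)^2n^2$. Adjoin the points found to $\Gamma$.
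\item Let $I$ be an upper bound for $N\Reg(\Gamma)^{1/2}$, correct to within a factor $2$. Return $\Gamma$ and its rank if
\begin{itemize}
\item $2^{\operatorname{rank}\Gamma}=\#\Sel_{2n}/\#\Sel_n$ and $I\le n$, and
\item for each prime $p\le I$ the map $\Gamma/p\Gamma\to\prod_vE(k_v)/pE(k_v)$ is injective, where $v$ runs over the primes of $K$ outside $S$ of norm at most $n$.
\end{itemize}
\item Otherwise replace $n$ by $2n$ and go to Step (ii).
\end{enumerate}
\end{Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have
\begin{equation}\label{eqn:selorder}
\#\Sel_n=n^r\cdot\#\big(E(K)_{\rm tors}/nE(K)_{\rm tors}\big)\cdot\#\Sha(E/K)[n].
\end{equation}
So the ratio in Step (iv) is at least $2^r$. If the algorithm stops then $\Gamma$ has finite index in $E(K)$, and by Lemma~\ref{lem:lattice}(i) the index is at most $I$. If a prime $p$ divided the index then there would be $P\notin\Gamma$ with $pP\in\Gamma$. Since $\Gamma$ contains the torsion, $pP$ would be a non-zero element in the kernel of the map in Step (iv). Hence the output is correct.

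Each round takes time $(nH)^{O(1)}$, by Theorem~\ref{thm:descent}, Proposition~\ref{prop:search} and the bound $\nu\ll\log H$. The rank, relations and regulator of $\Gamma$ are found by applying LLL to the height pairing. By Lemma~\ref{lem:lattice}(i) a polynomial number of digits suffices for this.

Now let $W=H(2+\Reg)\,\#\Sha(E/K)[2^\infty]$, and suppose $n\ge W^c$ for a large constant $c$. We show that the round succeeds with probability at least $1-e^{-\sqrt n}$. This bounds the total expected time by $W^{O(1)}$.

Suppose that $\Gamma\ne E(K)$ at some point in Step (iii). By Lemma~\ref{lem:lattice}(iii) there is $P_0\notin\Gamma$ of length at most $n$. For each $P$ of length at most $n\sqrt\nu$, one of $P$ and $P+P_0$ is not in $\Gamma$. So by Lemma~\ref{lem:lattice}(ii) at least $n^r/(2N\Reg^{1/2})$ Selmer classes contain a point outside $\Gamma$ of length at most $n(\sqrt\nu+1)$. By \eqref{eqn:selorder} we have $\#\Sel_n\le n^rN\,\#\Sha(E/K)[2^\infty]$. The factors $n^r$ cancel, and so the next trial enlarges $\Gamma$ with probability at least $W^{-O(1)}$.

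Each enlargement either raises the rank or divides the covolume by at least $2$. The covolume lies between $1/N$ and $(nH)^{O(r)}$. So there are at most $O(\log^3(nH))$ enlargements. By Chernoff's inequality $\Gamma=E(K)$ at the end of Step (iii), with the stated probability.

It remains to check that the tests in Step (iv) are then passed. The first holds by \eqref{eqn:selorder} and our choice of $n$. For the second, let $p\le I$ and $P\in E(K)\setminus pE(K)$. Let $G$ be the Galois group of the field cut out by $E[p]$ and $\delta(P)$. Then $\delta(P)$ is non-trivial on some cyclic subgroup of $G$. This is clear if it is non-trivial on the subgroup fixing $E[p]$. Otherwise it is inflated from a subgroup of $\operatorname{GL}_2({\mathbb F}_p)$, whose Sylow $p$-subgroups are cyclic. By \eqref{eqn:disc} and the Chebotarev density theorem under GRH \cite[Section 2]{Serre}, a generator of this cyclic subgroup is the Frobenius at a prime $v\nmid p$ outside $S$ of norm at most $(p\log H)^{O(1)}\le n$. Then $P\notin pE(k_v)$, as required.
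\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bsd}]
By modularity and the convexity bound we have $|L(E,s)|\le H^{O(1)}$ on the circle $|s-1|=1$. Cauchy's inequality gives the same bound for $L^{(r)}(E,1)/r!$, uniformly in $r$. The real period is $\gg H^{-1/12}$, and the torsion subgroup is bounded. So the Birch and Swinnerton-Dyer formula gives $\Reg\cdot\#\Sha(E/\Q)\le H^{O(1)}$. Since $\Reg\ge N^{-2}$, each of the two factors is at most $H^{O(1)}$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\section{An example}

\begin{Example}
Let $p\equiv5,7\pmod8$ be prime. The curve $y^2=x^3-p^2x$ has rank $1$ over $\Q$ (see \cite{Monsky}), and has $\nu=3$ and $D=1$. We apply Theorem~\ref{thm:points} with $T=4,8,16,\dots$ until a point of infinite order appears. Under GRH this finds a rational right-angled triangle of area $p$, in time polynomial in the number of digits of the smallest such triangle. This is the analogue for these curves of the continued fraction method for Pell's equation, whose running time is also polynomial in the size of its answer.
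\end{Example}

\begin{thebibliography}{99}

\bibitem{Bach} E. Bach, Improved approximations for Euler products, in \emph{Number theory (Halifax, 1994)}, CMS Conf. Proc. 15, AMS, 1995, 13--28.

\bibitem{Ban} W. Banaszczyk, New bounds in some transference theorems in the geometry of numbers, \emph{Math. Ann.} 296 (1993), 625--635.

\bibitem{BPW} K. de Boer, A. Pellet-Mary and B. Wesolowski, Rigorous methods for computational number theory, arXiv:2512.01588.

\bibitem{BL} J.A. Buchmann and H.W. Lenstra, Jr., Approximating rings of integers of number fields, \emph{J. Th\'eor. Nombres Bordeaux} 6 (1994), 221--260.

\bibitem{Copp} D. Coppersmith, Small solutions to polynomial equations, and low exponent RSA vulnerabilities, \emph{J. Cryptology} 10 (1997), 233--260.

\bibitem{CFOSS} J.E. Cremona, T.A. Fisher, C. O'Neil, D. Simon and M. Stoll, Explicit $n$-descent on elliptic curves III. Algorithms, \emph{Math. Comp.} 84 (2015), 895--922.

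\bibitem{CKMZ} T. Csah\'ok, P. Kutas, M. Montessinos and G. Z\'abr\'adi, Explicit isomorphisms of quaternion algebras over quadratic global fields, arXiv:2007.06981.

\bibitem{ElkiesHeegner} N.D. Elkies, Heegner point computations, in \emph{ANTS-I}, Lecture Notes in Comput. Sci. 877, Springer, 1994, 122--133.

\bibitem{Elkies} N.D. Elkies, Rational points near curves and small nonzero $|x^3-y^2|$ via lattice reduction, in \emph{ANTS-IV}, Lecture Notes in Comput. Sci. 1838, Springer, 2000, 33--63.

\bibitem{F12} T.A. Fisher, Finding rational points on elliptic curves using 6-descent and 12-descent, arXiv:0711.3774.

\bibitem{Fhigher} T.A. Fisher, Higher descents on an elliptic curve with a rational 2-torsion point, arXiv:1509.03234.

\bibitem{FS} T.A. Fisher and G.F. Sills, Local solubility and height bounds for coverings of elliptic curves, arXiv:1103.4944.

\bibitem{HT} D.R. Heath-Brown and D. Testa, Counting rational points on cubic curves, arXiv:0909.4246.

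\bibitem{Hindry} M. Hindry, Why is it difficult to compute the Mordell--Weil group?, in \emph{Diophantine geometry}, CRM Series 4, Ed. Norm., Pisa, 2007, 197--219.

\bibitem{IR} G. Ivanyos and L. R\'onyai, Finding maximal orders in semisimple algebras over $\Q$, \emph{Comput. Complexity} 3 (1993), 245--261.

\bibitem{IRS} G. Ivanyos, L. R\'onyai and J. Schicho, Splitting full matrix algebras over algebraic number fields, \emph{J. Algebra} 354 (2012), 211--223.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, AMS Colloq. Publ. 53, 2004.

\bibitem{Kutas} P. Kutas, Splitting quaternion algebras over quadratic number fields, arXiv:1606.01053.

\bibitem{Lenstra} H.W. Lenstra, Jr., Algorithms in algebraic number theory, \emph{Bull. Amer. Math. Soc.} 26 (1992), 211--244.

\bibitem{Manin} Yu.I. Manin, Cyclotomic fields and modular curves, \emph{Russian Math. Surveys} 26 (1971), no. 6, 7--78.

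\bibitem{Monsky} P. Monsky, Mock Heegner points and congruent numbers, \emph{Math. Z.} 204 (1990), 45--67.

\bibitem{Serre} J.-P. Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev, \emph{Publ. Math. IH\'ES} 54 (1981), 123--201.

\bibitem{Siksek} S. Siksek, Infinite descent on elliptic curves, \emph{Rocky Mountain J. Math.} 25 (1995), 1501--1538.

\bibitem{Silverman} J.H. Silverman, The difference between the Weil height and the canonical height on elliptic curves, \emph{Math. Comp.} 55 (1990), 723--743.

\bibitem{Stoll} M. Stoll, Implementing 2-descent for Jacobians of hyperelliptic curves, \emph{Acta Arith.} 98 (2001), 245--277.

\bibitem{SD} H.P.F. Swinnerton-Dyer, $2^n$-descent on elliptic curves for all $n$, \emph{J. Lond. Math. Soc.} 87 (2013), 707--723.

\end{thebibliography}

\end{document}
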